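\documentclass[reqno,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{condition}[theorem]{Condition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\er{\nopagebreak\mbox{\ }\hfill$\diamondsuit$}

\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathcal{K}}
\newcommand\Har{\operatorname{Har}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Traces and regular representations of C$^*$-simple locally compact groups}
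\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A discrete group with simple reduced C$^*$-algebra has a unique trace and a factorial regular representation. We show that both conclusions fail for locally compact groups. Given a metrizable Choquet simplex $\Delta$ and a point $\omega\in\Delta$, we construct a second countable unimodular totally disconnected group $G$ such that $C^*_r(G)$ is simple and its densely defined lower semicontinuous traces form the cone over $\Delta$, with the Plancherel trace corresponding to $\omega$. As a consequence, every abelian von Neumann algebra with separable predual is the center of the von Neumann algebra of a C$^*$-simple group. The groups are obtained as limits of groups of Burger--Mozes type acting on trees of infinite degree.
\end{abstract}

\maketitle

\section*{Introduction}

A locally compact group $G$ is called C$^*$-simple if its reduced C$^*$-algebra $C^*_r(G)$ is simple. The first example, the free group on two generators, was found by Powers~\cite{Pow}, whose averaging argument shows at the same time that the canonical trace is the only tracial state. For a long time the two properties were established together, and whether a C$^*$-simple group can have several traces was one of the basic questions of the subject, see the survey of de la Harpe~\cite{dlH}. For discrete groups, where the question originated, it was answered by Breuillard, Kalantar, Kennedy and Ozawa~\cite{BKKO}. Building on~\cite{KK}, they proved that the trace is unique exactly when the amenable radical is trivial, which is the case for every C$^*$-simple group. Haagerup~\cite{Haa} and Kennedy~\cite{Ken} then showed that every discrete C$^*$-simple group has the averaging property used by Powers.

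Much less is understood about nondiscrete groups. Raum~\cite{Rau} proved that a C$^*$-simple group is totally disconnected, and Suzuki~\cite{Suz1} constructed nondiscrete examples. These groups have no bounded traces~\cite{KR}, and the role of the canonical trace is taken over by the Plancherel weight. The question therefore becomes whether, for a C$^*$-simple group $G$, the Plancherel weight is up to a scalar the only densely defined lower semicontinuous trace on $C^*_r(G)$, or the only KMS weight for the modular flow if $G$ is not unimodular. A weaker form of it asks whether the group von Neumann algebra $L(G)$ is a factor, which for discrete groups is elementary. The answers obtained so far have been positive. Suzuki~\cite{Suz2} realized every totally disconnected group as an open subgroup of a C$^*$-simple group and proved uniqueness and factoriality for the groups he constructed, while Mukohara~\cite{Muk} derived simplicity together with uniqueness from an averaging property satisfied by completions of certain generalized Baumslag--Solitar groups. To our knowledge, both forms of the question have remained open in general.

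We show that both have a negative answer, and that simplicity in fact says nothing about the traces. If $G$ is second countable, unimodular and C$^*$-simple, then for general reasons its traces form a cone over a metrizable Choquet simplex, with a distinguished element given by the Plancherel trace. Our main result, Theorem~\ref{thm:main}, is that every such cone occurs, with any of its nonzero elements as the distinguished one. In particular, $L(G)$ can be a direct sum of two factors, it can have diffuse center, and it can be a factor while $C^*_r(G)$ has uncountably many extremal rays of traces.

The idea comes from the work of Neshveyev and Schwartz~\cite{NS} on non-Hausdorff \'etale groupoids. In the language of groups, they consider permutation representations in which every point is fixed by one of finitely many given nontrivial elements. Such a covering by fixed point sets tends to create a kernel. For instance, if $a$ and $c$ commute and every point is fixed by one of them, then $(a-1)(c-1)$ acts as zero, see~\cite[Proposition~1.8 and Section~4]{NS}. On the other hand, their example based on the three subgroups of order two in $(\Z/2\Z)^2$ shows that the kernel can be removed by admitting more stabilizers, all of them still nontrivial~\cite[Example~1.11]{NS}. For amenable discrete groups, Hume~\cite{Hum} has recently traced the second phenomenon to torsion elements with finite conjugacy classes. We use both observations, with compact subgroups in place of finite sets of elements. The first one produces central projections for groups acting on trees. The second one allows us to choose which central summands of a given group C$^*$-algebra survive in this way and which get merged into one. By repeating the procedure we make the summands follow an essentially arbitrary Markov chain. The limit algebra is simple, since every summand eventually takes part in a merger, and its traces are the positive harmonic functions of the chain.

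The other ingredients are borrowed as well. The groups acting on trees are a variant of the universal groups of Burger and Mozes~\cite{BM}, which were extended to infinite degree by Smith~\cite{Smi}. Their representations are handled by an argument going back to Ol'shanskii~\cite{Ols}, and the merging is done by Powers averaging. Writing $C^*_r(G)$ as an inductive limit over open subgroups modulo compact normal subgroups is the method of~\cite{Suz1}, with the necessary difference that our quotients are not discrete (see Remark~\ref{rem:discrete}). The passage from simplices to Markov chains relies on a theorem of Blackadar~\cite{Bla} and Goodearl~\cite{Goo}.

Our groups are strictly increasing unions of open subgroups. We do not know whether a compactly generated C$^*$-simple group can have several traces.

\bigskip

\section{\texorpdfstring{C$^*$}{C*}-algebras of totally disconnected groups}\label{sec:prelim}

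Unless stated otherwise, $G$, $G_n$ and $H$ denote second countable unimodular totally disconnected locally compact groups, each with a fixed Haar measure $\mu$. Ideals are closed and two-sided. We view the operators $\lambda_g$ of the left regular representation as multipliers of $C^*_r(G)$ and identify $f\in C_c(G)$ with $\int f(g)\lambda_g\,d\mu(g)$.

For a compact subgroup $K\subset G$ and a continuous homomorphism $\chi\colon K\to\{\pm1\}$, consider the projections
$$
p_{K,\chi}=\int_K\chi(k)\lambda_k\,dk\qquad\text{and}\qquad p_K=p_{K,1}
$$
in $M(C^*_r(G))$, where $dk$ is the Haar probability measure on $K$. In every nondegenerate representation of $C^*_r(G)$ the element $p_K$ acts as the projection onto the $K$-fixed vectors. We have
\begin{equation}\label{eq:index-two}
p_{\ker\chi}=p_K+p_{K,\chi}\qquad\text{if}\quad\chi\ne1.
\end{equation}
If $K$ is open, these projections lie in $C_c(G)$. The projections $p_K$ for compact open $K$ form an approximate unit of $A=C^*_r(G)$, so
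$$
A^\infty=\bigcup_{K\ \text{compact open}}p_KAp_K
$$
is a dense $*$-subalgebra of $A$.

By a \emph{trace} we mean a linear functional $\psi$ on $A^\infty$ such that $\psi(a^*a)\ge0$ and $\psi(ab)=\psi(ba)$ for all $a,b\in A^\infty$. Its restriction to $p_KAp_K$ is bounded, of norm $\psi(p_K)$. The formula $a\mapsto\sup_K\psi(p_Kap_K)$, $a\in A_+$, identifies such functionals with the densely defined lower semicontinuous traces on $A$. We denote by $T(G)$ the cone of traces, with the topology of pointwise convergence on $A^\infty$.

The Plancherel trace $\tau\in T(G)$ is given on $p_KAp_K$ by $\tau(a)=(a\xi_K,\xi_K)$, where $\xi_K\in L^2(G)$ is the characteristic function of $K$ divided by $\mu(K)$. Thus $\tau(f)=f(e)$ for locally constant $f\in C_c(G)$. It is faithful, because the right translates of $\xi_K$ span a dense subspace of $p_KL^2(G)$.

\begin{lemma}\label{lem:full}
Let $y\in M(A)$ be a central projection and $\K$ be a set of compact open subgroups such that the ideal $yA$ is generated by the projections $p_K$, $K\in\K$. If two traces agree on $p_KAp_K$ for all $K\in\K$, then they agree on $yA^\infty$.
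\end{lemma}

\bp
Fix a compact open subgroup $L$ and put $q=yp_L$. There are finitely many $K_j\in\K$, $b_j\in qAp_{K_j}$ and $c_j\in p_{K_j}Aq$ such that $\|q-\sum_jb_jc_j\|<1$. Then $\sum_jb_jc_j$ is invertible in $qAq$, so after changing the elements $b_j$ we may assume that it equals $q$. For every trace $\psi$ and $a\in qAq$ we get $\psi(a)=\sum_j\psi(c_jab_j)$, and $c_jab_j\in p_{K_j}Ap_{K_j}$.
\ep

We will pass from one group to another in the following way.

\begin{definition}
An \textbf{enlargement} of $G$ is a group $H$ together with an open subgroup $\Lambda\subset H$ and a continuous proper surjective homomorphism $\sigma\colon\Lambda\to G$ that pushes the restriction of the Haar measure of $H$ forward to the Haar measure of $G$.
\end{definition}

The condition on the measures can always be met by rescaling the Haar measure of $H$. Given an enlargement, let $F=\ker\sigma$. This is a compact group, $p_FL^2(\Lambda)\cong L^2(G)$, and the representation of $\Lambda$ on $L^2(H)$ is a multiple of the regular one. Hence the map $f\mapsto f\circ\sigma$ extends to an isomorphism
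$$
\iota\colon C^*_r(G)\to p_FC^*_r(\Lambda)\subset C^*_r(H).
$$
Since $C^*_r(\Lambda)$ contains an approximate unit of $C^*_r(H)$, we can further extend $\iota$ to an embedding of the multiplier algebras, with $\iota(1)=p_F$ and $\iota(\lambda_{\sigma(g)})=\lambda_gp_F$ for $g\in\Lambda$. We have $\tau\circ\iota=\tau$, and
\begin{equation}\label{eq:iota}
\iota(p_{K,\chi})=p_{\sigma^{-1}(K),\chi\circ\sigma},\qquad p_B\,\iota(a)=\iota(p_{\sigma(B)}a)
\end{equation}
for all compact subgroups $K\subset G$, $B\subset\Lambda$ and all $a\in M(C^*_r(G))$. Enlargements can be composed, and this corresponds to composing the embeddings $\iota$.

\begin{lemma}\label{lem:limit}
Assume $G_{n+1}$ is an enlargement of $G_n$ for every $n\ge0$. Then there is a group $G$ that is an enlargement of all the groups $G_n$, compatibly with the given ones, such that
\begin{enumerate}
\item the union of the increasing sequence of subalgebras $C^*_r(G_n)$ is dense in $C^*_r(G)$;
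\item restriction defines an affine homeomorphism $T(G)\to\varprojlim T(G_n)$.
\end{enumerate}
\end{lemma}

\bp
Let $\sigma_n\colon\Lambda_n\to G_n$, $\Lambda_n\subset G_{n+1}$, be the given homomorphisms. Put
$$
L_n=\Big\{(g_m)_m\in\prod_{m\ge n}G_m\ \Big|\ g_{m+1}\in\Lambda_m\ \text{and}\ \sigma_m(g_{m+1})=g_m\ \text{for all}\ m\ge n\Big\}.
$$
The projection $L_n\to G_n$ is surjective, and it is proper, because the preimage of a compact set is an inverse limit of compact sets. So $L_n$ is a second countable totally disconnected locally compact group, the kernel $F_n$ of this projection is compact, and $L_n$ is unimodular. By deleting the first term of a sequence we identify $L_n$ with an open subgroup of $L_{n+1}$, namely, with the preimage of $\Lambda_n$. Let $G=\bigcup_nL_n$, with the topology in which every $L_n$ is an open subgroup. Normalize its Haar measure so that $G$ is an enlargement of $G_0$. It is then an enlargement of every $G_n$.

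The compact groups $F_n$ decrease and have trivial intersection. Therefore, given a compact open subgroup $K\subset G$, we have $F_n\subset K\subset L_n$ for all large $n$, and every $K$-biinvariant function in $C_c(G)$ comes from $C_c(G_n)$ for all large $n$. It follows that $p_KC^*_r(G)p_K$ is the closure of the increasing union of its unital subalgebras $p_KC^*_r(G_n)p_K$. This gives (1). It also gives (2), as the norm of a trace on any of these algebras is its value at $p_K$.
\ep

The central projections we are going to keep track of are of a special kind.

\begin{definition}
A \textbf{sign projection} in $C^*_r(G)$ is a projection $p_{K,\chi}$, where $K\subset G$ is an open pro-$2$ subgroup and $\chi\colon K\to\{\pm1\}$ is a continuous, possibly trivial, homomorphism. A \textbf{partition} of $C^*_r(G)$ is a finite family $(z_s)_{s\in S}$ of mutually orthogonal central projections in $M(C^*_r(G))$ with sum $1$ such that every ideal $z_sC^*_r(G)$ is generated by the sign projections it contains.
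\end{definition}

By~\eqref{eq:iota}, if the kernel of an enlargement is a pro-$2$ group, then $\iota$ maps sign projections to sign projections.

\begin{example}\label{ex:klein}
Let $K$ and $L$ be compact open subgroups. The product $p_{L,\chi}\lambda_gp_K$ is zero if and only if $\chi$ is nontrivial on $L\cap gKg^{-1}$. So $p_{L,\chi}$ annihilates the ideal generated by $p_K$ exactly when $G/K$ is covered by the fixed point sets of the elements of $\chi^{-1}(-1)$. This is the form that \cite[Condition~1.6]{NS} takes in our setting.

For $V=(\Z/2\Z)^m$, the minimal projections of $C^*(V)$ are the sign projections $e_\theta=p_{V,\theta}$, $\theta\in\hat V$. By~\eqref{eq:index-two} we have $p_{\ker\theta}=e_1+e_\theta$ for $\theta\ne1$. Hence every ideal containing $e_1$ is generated by projections $p_K$ with $K$ of index at most two. For $m=2$ and the ideal $C^*(V)$ this is the fact behind~\cite[Example~1.11]{NS}.\er
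\end{example}

\bigskip

\section{\texorpdfstring{C$^*$}{C*}-algebras of groups of Burger--Mozes type}\label{sec:tree}

In this section we fix a group $G$, put $A=C^*_r(G)$, and fix a central projection $z\ne1$ in $M(A)$. Let $\K$ be the set of open pro-$2$ subgroups $K\subset G$ such that $zp_K=0$. It is countable and invariant under conjugation. We make the following assumption.

\begin{condition}\label{cond}
The ideal $(1-z)A$ is generated by the projections $p_K$, $K\in\K$.
\end{condition}

The next result says that $G$ can then be enlarged so that the summands of $zA$ stay apart, while the ideals and traces of $(1-z)A$ are merged.

\begin{proposition}\label{prop:tree}
Under Condition~\ref{cond}, there exist an enlargement $H$ of $G$ with pro-$2$ kernel and, for every central projection $y\le z$ in $M(A)$, a central projection $\tilde y\in M(C^*_r(H))$ such that
\begin{enumerate}
\item the map $y\mapsto\tilde y$ preserves orthogonality and finite orthogonal sums, we have $\tilde y\,\iota(a)=\iota(ya)$ for all $a\in A$, and the ideal $\tilde y\,C^*_r(H)$ is generated by $\iota(yA)$;
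\item the ideal $(1-\tilde z)C^*_r(H)$ is generated by sign projections;
\item every ideal of $C^*_r(H)$ that intersects $\iota((1-z)A)$ nontrivially contains $\iota((1-z)A)$;
\item for every $\psi\in T(H)$ there is $c\ge0$ such that $\psi\circ\iota=c\tau$ on $(1-z)A^\infty$.
\end{enumerate}
\end{proposition}

We first describe $H$ and then verify its properties one at a time. Consider the countable $G$-set
$$
X=\bigsqcup_{K\in\K}(G/K)\times\N.
$$
The stabilizer $G_x$ of every point $x\in X$ belongs to $\K$, and every $K\in\K$ is the stabilizer of infinitely many points. Let $W$ be the free product of groups of order two with generators $t_x$, $x\in X$. Its Cayley graph is a tree with vertex set $W$ and edges $\{v,vt_x\}$. We call $x$ the color of such an edge, and we write $o$ for the unit of $W$ viewed as a vertex.

An element $g$ of $H$ consists of an automorphism $v\mapsto gv$ of this tree and a family of elements $\sigma(g,v)\in G$, $v\in W$, such that
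$$
g(vt_x)=(gv)\,t_{\sigma(g,v)x}\qquad\text{for all}\quad v\in W,\ x\in X.
$$
The product is given by composing the automorphisms and by the rule
$$
\sigma(gh,v)=\sigma(g,hv)\sigma(h,v).
$$
If $G$ acts faithfully on $X$, the family is determined by the automorphism, and $H$ is the universal group with local action $G$ in the sense of~\cite{BM}.

Given vertices $u,u'$ and a family $(\sigma_v)_{v\in W}$ in $G$, there is $g\in H$ with $gu=u'$ and $\sigma(g,v)=\sigma_v$ for all $v$ if and only if
\begin{equation}\label{eq:compatible}
\sigma_v^{-1}\sigma_{vt_x}\in G_x\qquad\text{for all}\quad v\in W,\ x\in X,
\end{equation}
and such an element is unique. Indeed, \eqref{eq:compatible} means that the two ends of every edge prescribe the same color for its image. Starting from $u$, we can then define $g$ by induction on the distance to $u$. The result is a locally bijective map of the tree to itself, hence an automorphism.

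We give $H$ the topology induced by the embedding $g\mapsto(go,(\sigma(g,v))_v)$ into $W\times G^W$, with $W$ discrete. As the groups $G_x$ are open, the maps $g\mapsto gv$ and $g\mapsto g^{-1}v$ are locally constant, so the group operations are continuous and the vertex stabilizers $H_v$ are open. By~\eqref{eq:compatible}, the group $\Lambda=H_o$ is homeomorphic to the product of $G$ and of the compact groups $G_x$, one for each edge, in such a way that the homomorphism $\sigma=\sigma(\cdot,o)\colon\Lambda\to G$ becomes the first projection. Thus $H$ is second countable, totally disconnected and locally compact, and $\sigma$ is proper and surjective.

We view $W$ as a subgroup of $H$, acting by left translations with trivial families. Then $H$ is generated by the open unimodular subgroup $\Lambda$ and the involutions $t_x$, so it is unimodular. With a suitable Haar measure, $H$ is therefore an enlargement of $G$.

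For adjacent vertices $v$ and $w$, denote by $W_{vw}$ the set of vertices that are closer to $w$ than to $v$. Define closed subgroups of $H$ by
$$
F_u=\{g\in H_u\mid\sigma(g,u)=e\},\qquad B_{vw}=\bigcap_{u\notin W_{vw}}F_u.
$$
Conjugation by $g\in H$ maps $F_u$ onto $F_{gu}$ and $B_{vw}$ onto $B_{gv,gw}$. As $F_o=\ker\sigma$, all these groups are compact. For $w\ne o$, we denote by $w'$ the neighbor of $w$ that is closer to $o$.

\begin{lemma}\label{lem:subgroups}
Let $v$ and $w$ be joined by an edge of color $x$. Then
\begin{enumerate}
\item $H_v\cap H_w=B_{vw}\times B_{wv}$, and this is an open pro-$2$ subgroup of $H$;
\item the homomorphism $\sigma(\cdot,w)$ maps $B_{vw}$ onto $G_x$;
\item the groups $B_{wu}$, where $u$ runs through the neighbors of $w$, generate a dense subgroup of~$F_w$;
\item every neighborhood of the unit in $H$ contains $B_{u'u}$ for all but finitely many $u\ne o$.
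\end{enumerate}
\end{lemma}

\bp
(1) The elements of $F_v$ fix all neighbors of $v$, so $B_{vw}\subset H_v\cap H_w$, and similarly for $B_{wv}$. These two groups preserve the complementary sets $W_{vw}$ and $W_{wv}$, and each of them acts trivially, with trivial families, on one of these sets. Hence they commute and intersect trivially. If $g\in H_v\cap H_w$, then $\sigma(g,v),\sigma(g,w)\in G_x$. Therefore~\eqref{eq:compatible} remains true if we replace the family of $g$ by $e$ on one of the two sets. This decomposes $g$ into a product of elements of $B_{vw}$ and $B_{wv}$.

For $r\ge0$, let $N_r$ be the closed normal subgroup of $H_v\cap H_w$ consisting of the elements that lie in $F_u$ for all $u$ at distance less than $r$ from $\{v,w\}$. It fixes all vertices at distance at most $r$. For a vertex $u$ at distance $r$, the map $\sigma(\cdot,u)$ is a homomorphism on $N_r$. As $N_r$ fixes a neighbor of $u$, this homomorphism takes values in a group from $\K$. So $N_r/N_{r+1}$ embeds into a product of pro-$2$ groups. Since $N_0=H_v\cap H_w$ is compact and $\bigcap_rN_r$ is trivial, $N_0$ is a pro-$2$ group.

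(2) The image is contained in $G_x$ by (1). Conversely, for $k\in G_x$, the family equal to $k$ on $W_{vw}$ and to $e$ elsewhere satisfies~\eqref{eq:compatible}, and the corresponding element fixing $v$ lies in $B_{vw}$.

(3) Take $g\in F_w$. If we keep its family on finitely many of the sets $W_{wu}$ and replace it by $e$ elsewhere, we get a product of elements of the groups $B_{wu}$. These products converge to $g$.

(4) A neighborhood of the unit contains $\bigcap_{y\in Y}F_y$ for some finite set $Y\subset W$. This group contains $B_{u'u}$, unless $u$ lies on the path from $o$ to a vertex in $Y$.
\ep

In particular, the kernel $F_o$ of the enlargement is a pro-$2$ group. We can now construct the central projections. For a central projection $y\le z$ in $M(A)$, the projection $\iota(y)$ commutes with $\lambda_g$ for all $g\in H_o$. So for every vertex $w$ we can define
$$
y_w=\lambda_g\iota(y)\lambda_g^*\le p_{F_w},\qquad\text{where}\quad g\in H,\ go=w.
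$$

\begin{lemma}\label{lem:central}
The projections $y_w$, $w\in W$, are mutually orthogonal, and their sum converges strictly to a central projection $\tilde y\in M(C^*_r(H))$. These projections have property (1) of Proposition~\ref{prop:tree}.
\end{lemma}

\bp
We claim that
\begin{equation}\label{eq:kill}
p_{B_{vw}}y_w=0\qquad\text{for all adjacent}\ v\ \text{and}\ w.
\end{equation}
It is enough to consider $w=o$ and $v=t_x$. By~\eqref{eq:iota} and Lemma~\ref{lem:subgroups}(2), the product is then equal to $\iota(p_{G_x}y)$, which is zero, since $G_x\in\K$ and $y\le z$.

Given $u\ne w$, let $v$ be the neighbor of $w$ on the path to $u$. Then $B_{vw}\subset F_u$, so~\eqref{eq:kill} gives
\begin{equation}\label{eq:orthogonal}
p_{F_u}y_w=0\qquad\text{for all}\quad u\ne w.
\end{equation}
Hence the projections $y_w$ are mutually orthogonal. If $L\subset H$ is a compact open subgroup, then $p_Ly_w=0$ for all but finitely many $w$, by~\eqref{eq:kill} and Lemma~\ref{lem:subgroups}(4). It follows that $\tilde y=\sum_wy_w$ converges strictly. Conjugation by $H$ permutes the summands, so $\tilde y$ is central.

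The map $y\mapsto\tilde y$ is clearly additive on orthogonal projections, and it preserves orthogonality by~\eqref{eq:orthogonal}. As $\iota(a)=p_{F_o}\iota(a)$, the same identity shows that $\tilde y\,\iota(a)=y_o\iota(a)=\iota(ya)$. Finally, let $J\subset\tilde y\,C^*_r(H)$ be the ideal generated by $\iota(yA)$. For every compact open subgroup $L\subset\Lambda$ we have $p_Ly_o=\iota(p_{\sigma(L)}y)\in J$. Hence $C^*_r(H)y_o\subset J$, and by conjugation $C^*_r(H)y_w\subset J$ for all $w$. Therefore $J=\tilde y\,C^*_r(H)$.
\ep

The complement of $\tilde z$ is dealt with by a version of the argument in~\cite{Ols}.

\begin{lemma}\label{lem:sign}
The ideal $(1-\tilde z)C^*_r(H)$ is generated by sign projections.
\end{lemma}

\bp
Let $\pi$ be a nonzero nondegenerate representation of $C^*_r(H)$ with $\pi(\tilde z)=0$. It suffices to find a sign projection $q$ such that $\tilde zq=0$ and $\pi(q)\ne0$.

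\smallskip
\underline{Case $\pi(p_{F_o})\ne0$:}\\
As $p_Lp_{F_o}\in\iota(A)$ for all compact open $L\subset\Lambda$, the representation $\pi\circ\iota$ is nonzero. It vanishes on~$zA$, so by Condition~\ref{cond} there is $K\in\K$ with $\pi(\iota(p_K))\ne0$. We take $q=\iota(p_K)$.

\smallskip
\underline{Case $\pi(p_{F_o})=0$:}\\
Then none of the groups $F_u$ has a nonzero fixed vector. Take a nonzero vector $\xi$ with open stabilizer. The set of $w\ne o$ such that $B_{w'w}$ does not fix $\xi$ is nonempty by Lemma~\ref{lem:subgroups}(3) and finite by Lemma~\ref{lem:subgroups}(4). Choose $w$ in this set at maximal distance from $o$, and put
$$
B=B_{w'w},\qquad B'=B_{ww'},\qquad\eta=\pi(1-p_B)\xi\ne0.
$$
If $u\ne w'$ is a neighbor of $w$, then $B_{wu}$ fixes $\xi$ by maximality, and it fixes $\pi(p_B)\xi$, since $B_{wu}\subset B$. So it fixes $\eta$. As $F_w$ does not fix $\eta$, Lemma~\ref{lem:subgroups}(3) implies that $B'$ does not fix $\eta$. Thus the projection
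$$
d=(1-p_B)(1-p_{B'})
$$
satisfies $\pi(d)\ne0$. On the other hand, every group $F_u$ contains one of the commuting groups $B$ and~$B'$. Hence $dp_{F_u}=0$ for all $u$, and therefore $d\tilde z=0$.

Since $B$ is a second countable pro-$2$ group, it has a finite or infinite chain of open subgroups $B=O_0\supset O_1\supset\dots$ with trivial intersection, each of index two in the previous one. Let $\chi_j$ be the character of $O_j$ with kernel $O_{j+1}$. By~\eqref{eq:index-two} we have $p_{O_j,\chi_j}\le1-p_B$ and
$$
\pi(1-p_B)=\sum_j\pi(p_{O_j,\chi_j})
$$
in the strong operator topology. Choose $O'_k$ and $\chi'_k$ in the same way for $B'$. Then there are $j$ and~$k$ such that $q=p_{O_j,\chi_j}p_{O'_k,\chi'_k}$ is not in the kernel of $\pi$. By Lemma~\ref{lem:subgroups}(1) this is a sign projection, defined by the open subgroup $O_j\times O'_k$. As $q\le d$, we have $\tilde zq=0$.
\ep

The remaining two properties follow from the averaging argument of Powers~\cite{Pow}.

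\begin{lemma}\label{lem:powers}
Let $K\in\K$, let $x_1,x_2,\dots$ be different points of $X$ with stabilizer $K$, and put $t_k=t_{x_k}$. Then the unitaries $\lambda_{t_k}$ commute with $\iota(p_K)$, and
$$
\frac1N\sum^N_{k=1}\lambda_{t_k}\iota(a)\lambda_{t_k}^*\to\frac{\tau(a)}{\tau(p_K)}\,\iota(p_K)\qquad\text{in norm for all}\quad a\in p_KAp_K.
$$
\end{lemma}

\bp
For every $k$, the group $\sigma^{-1}(K)$ consists of the elements fixing the vertices $o$ and $t_k$. The translation by $t_k$ exchanges these vertices, so it normalizes $\sigma^{-1}(K)$. This proves the first claim.

For the second one we may assume that $a$ is a $K$-biinvariant function in $C_c(G)$ and, by subtracting a multiple of $p_K$, that $\tau(a)=0$. Then $a$ vanishes on $K$, so $\iota(a)$ is supported on elements that fix $o$ and move $t_k$. Hence $b_k=\lambda_{t_k}\iota(a)\lambda_{t_k}^*$ is supported on elements that fix $t_k$ and move $o$. Such an element maps the complement of $W_k=W_{o,t_k}$ into $W_k$. Let $E_k$ be the projection in $L^2(H)$ onto the functions supported on $\{h\mid ho\in W_k\}$. Then $(1-E_k)b_k(1-E_k)=0$, that is,
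$$
b_k=E_kb_k+(1-E_k)b_kE_k.
$$
The sets $W_k$ are disjoint, so the projections $E_k$ are mutually orthogonal. Therefore the sums over $1\le k\le N$ of either term have norm at most $\sqrt N\|a\|$, and we get $\|\frac1N\sum^N_{k=1}b_k\|\le2\|a\|/\sqrt N$.
\ep

\bp[Proof of Proposition~\ref{prop:tree}]
Parts (1) and (2) are Lemmas~\ref{lem:central} and~\ref{lem:sign}. For the other two, note that
\begin{equation}\label{eq:positive}
\tau(p_Lp_Kp_L)=\tau(p_Kp_Lp_K)=\frac{\mu(K\cap L)}{\mu(K)\mu(L)}>0\qquad\text{for all}\quad K,L\in\K.
\end{equation}

(3) Let $J$ be an ideal of $C^*_r(H)$ such that the ideal $I=\iota^{-1}(J)\cap(1-z)A$ of $A$ is nonzero. By Condition~\ref{cond}, $Ip_K\ne0$ for some $K\in\K$, so $I\cap p_KAp_K$ contains a nonzero positive element. As $\tau$ is faithful, Lemma~\ref{lem:powers} shows that $p_K\in I$. For any $L\in\K$ we can now apply the same lemma to $p_Lp_Kp_L\in I$ and conclude from~\eqref{eq:positive} that $p_L\in I$. Hence $I=(1-z)A$.

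(4) In the notation of Lemma~\ref{lem:powers}, the elements $\lambda_{t_k}\iota(p_K)$ are unitaries in $\iota(p_K)C^*_r(H)\iota(p_K)$, and $\psi$ is a bounded trace on this algebra. It follows that $\psi\circ\iota=c_K\tau$ on $p_KAp_K$ for some $c_K\ge0$. Since $\psi\circ\iota$ takes the same value at $p_Kp_Lp_K$ and $p_Lp_Kp_L$, from~\eqref{eq:positive} we see that $c_K$ does not depend on $K$. It remains to apply Lemma~\ref{lem:full}.
\ep

\bigskip

\section{Partitions and stochastic matrices}\label{sec:markov}

From now on we suppress the embeddings $\iota$ and regard the C$^*$-algebra of a group as a subalgebra of the C$^*$-algebra of its enlargement.

By~\eqref{eq:positive}, two orthogonal ideals cannot both contain projections of the form $p_K$. So Proposition~\ref{prop:tree} by itself can merge only very special collections of summands. Example~\ref{ex:klein} suggests a way around this: after multiplying by $(\Z/2\Z)^m$, we can merge any part of any summand, provided we also give up a small part of all the others.

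\begin{lemma}\label{lem:step}
Let $(z_s)_{s\in S}$ be a partition of $A=C^*_r(G)$ and $r_s\in(0,1]$, $s\in S$, be dyadic rationals. Then there exist an enlargement $H$ of $G$ and a partition $(z'_s)_{s\in S\sqcup\{*\}}$ of $C^*_r(H)$, with $z'_s=0$ whenever $r_s=1$, such that
\begin{enumerate}
\item for all $s\in S$ and $a\in A$ we have $z'_sa=z'_s(z_sa)$, and if $a\in A^\infty$, then
$$
\tau(z'_sa)=(1-r_s)\tau(z_sa),\qquad\tau(z'_*a)=\sum_{t\in S}r_t\,\tau(z_ta);
$$
\item every ideal of $C^*_r(H)$ that intersects $A$ nontrivially contains $z'_*A$;
\item for every $\psi\in T(H)$ there is $c\ge0$ such that $\psi(z'_*a)=c\,\tau(z'_*a)$ for all $a\in A^\infty$.
\end{enumerate}
\end{lemma}

\bp
Choose $V=(\Z/2\Z)^m$ such that all the numbers $r_s|V|$ are integers, and equip $V$ with the counting measure. Then $G\times V$ is an enlargement of its open subgroup $G$. Its reduced C$^*$-algebra is $A\otimes C^*(V)$, the embedding of $A$ is $a\mapsto a\otimes1$, and $\tau(a\otimes e_\theta)=\tau(a)/|V|$ for $a\in A^\infty$ and $\theta\in\hat V$. For every $s$ choose a set $\Theta_s\subset\hat V$ of cardinality $r_s|V|$ that contains the trivial character. Put
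$$
y_s=z_s\otimes\sum_{\theta\notin\Theta_s}e_\theta,\qquad z=\sum_{s\in S}y_s.
$$
Then
\begin{equation}\label{eq:leak}
1-z=\sum_{s\in S}\sum_{\theta\in\Theta_s}z_s\otimes e_\theta\ge1\otimes e_1.
\end{equation}

Let us check Condition~\ref{cond} for $G\times V$ and $z$. The ideal defined by $1-z$ is generated by the projections $p_{K,\chi}\otimes e_\theta$, where $p_{K,\chi}\le z_s$ is a sign projection and $\theta\in\Theta_s$. For such a projection consider the open pro-$2$ subgroup
$$
L=\{(k,v)\in K\times V\mid\chi(k)=\theta(v)\}.
$$
If $\chi$ and $\theta$ are both trivial, then $p_L=p_{K,\chi}\otimes e_\theta$. Otherwise~\eqref{eq:index-two} gives
$$
p_L=p_K\otimes e_1+p_{K,\chi}\otimes e_\theta.
$$
In both cases $p_{K,\chi}\otimes e_\theta\le p_L\le1-z$ by~\eqref{eq:leak}, as needed.

Let $H$ be the enlargement of $G\times V$ given by Proposition~\ref{prop:tree}, and put $z'_s=\tilde y_s$ and $z'_*=1-\tilde z$. The ideal of $A\otimes C^*(V)$ defined by $y_s$ is generated by the sign projections $p_{K,\chi}\otimes e_\theta$ with $p_{K,\chi}\le z_s$ and $\theta\notin\Theta_s$, and these remain sign projections in $C^*_r(H)$. Hence by parts (1) and (2) of that proposition we get a partition of $C^*_r(H)$, and
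$$
z'_sa=y_s(a\otimes1),\qquad z'_*a=(1-z)(a\otimes1)\qquad\text{for all}\quad a\in A.
$$
This implies (1). By~\eqref{eq:leak} we have $z'_*a\ne0$ for $a\ne0$, so (2) follows from Proposition~\ref{prop:tree}(3). Finally, (3) is a consequence of Proposition~\ref{prop:tree}(4).
\ep

For nonempty finite sets $S$ and $S'$, a matrix $P=(P(s,j))_{s\in S,j\in S'}$ is called stochastic if its entries are nonnegative and $\sum_jP(s,j)=1$ for all $s$. Iterating the lemma we can approximate any such matrix.

\begin{proposition}\label{prop:matrix}
Let $(z_s)_{s\in S}$ be a partition of $A=C^*_r(G)$, $P$ be a stochastic $S\times S'$ matrix with strictly positive entries, and $\eps>0$. Then there exist an enlargement $H$ of $G$, a partition $(z'_j)_{j\in S'}$ of $C^*_r(H)$ and a stochastic matrix $Q$, with $e^{-\eps}P\le Q\le e^\eps P$ entrywise, such that
\begin{enumerate}
\item $\tau(z'_ja)=\sum_{s\in S}Q(s,j)\tau(z_sa)$ for all $j\in S'$ and $a\in A^\infty$;
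\item every ideal of $C^*_r(H)$ that intersects $A$ nontrivially contains $A$;
\item the restriction of every $\psi\in T(H)$ to $A^\infty$ is a linear combination of the traces $\tau(z_s\,\cdot)$, $s\in S$, with nonnegative coefficients.
\end{enumerate}
\end{proposition}

\bp
We may assume that $S'=\{1,\dots,m\}$ and that this set is disjoint from $S$. Applying Lemma~\ref{lem:step} $m$ times, and giving the name $j$ to the index $*$ that appears at the $j$th step, we get successive enlargements with reduced C$^*$-algebras
$$
A=A_0\subset A_1\subset\dots\subset A_m
$$
and partitions $(z^{(j)}_s)_{s\in S\sqcup\{1,\dots,j\}}$ of $A_j$. Let $H$ be the last of these groups. The parameters $r^{(j)}_s$ of the $j$th step are chosen close to the numbers
$$
\rho^{(j)}_s=\frac{P(s,j)}{P(s,j)+\dots+P(s,m)}\quad(s\in S),\qquad\rho^{(j)}_k=0\quad(1\le k<j),
$$
with $r^{(m)}_s=\rho^{(m)}_s=1$ for $s\in S$. Then $z^{(m)}_s=0$ for $s\in S$, so the projections $z'_j=z^{(m)}_j$, $j\in S'$, form a partition of $A_m$.

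Iterating the formulas of Lemma~\ref{lem:step}(1), we obtain (1) with a stochastic matrix $Q$ whose entries are polynomials in the parameters. If we substitute the numbers $\rho^{(j)}_s$ for the parameters, the entry $Q(s,j)$ becomes
$$
\rho^{(j)}_s\prod_{k<j}(1-\rho^{(k)}_s)=P(s,j).
$$
So $e^{-\eps}P\le Q\le e^\eps P$ once the parameters are close enough to these numbers.

Consider the central multipliers $w_j=z^{(j)}_j$ and $u_j=\sum_{s\in S}z^{(j)}_s$ of $A_j$. We have $u_0=1$ and $u_m=0$. For $a\in A$, Lemma~\ref{lem:step}(1) shows that $u_j(u_{j-1}a)=u_ja$ and $z^{(j)}_k(u_{j-1}a)=0$ for $1\le k<j$. Hence $u_{j-1}a=u_ja+w_j(u_{j-1}a)$, and therefore
\begin{equation}\label{eq:pieces}
a=\sum^m_{j=1}w_j(u_{j-1}a),\qquad\text{with}\quad u_{j-1}a\in A_{j-1}.
\end{equation}

If an ideal $J$ of $A_m$ intersects $A$ nontrivially, then for every $j$ the ideal $J\cap A_j$ of $A_j$ intersects $A_{j-1}$ nontrivially. By Lemma~\ref{lem:step}(2) it contains $w_jA_{j-1}$. Together with~\eqref{eq:pieces} this proves (2).

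If $\psi\in T(H)$, then by parts (3) and (1) of Lemma~\ref{lem:step} there are numbers $c_j\ge0$ such that
$$
\psi(w_j(u_{j-1}a))=c_j\sum_{s\in S}r^{(j)}_s\tau(z^{(j-1)}_sa)=c_j\sum_{s\in S}r^{(j)}_s\prod_{k<j}(1-r^{(k)}_s)\,\tau(z_sa)
$$
for all $a\in A^\infty$. Summing over $j$ we get (3).
\ep

\bigskip

\section{Examples of \texorpdfstring{C$^*$}{C*}-simple groups with many traces}\label{sec:examples}

For a Choquet simplex $\Delta$, denote by $\R_+\Delta$ the cone over $\Delta$, that is, the cone of positive linear functionals on the space of continuous affine functions on $\Delta$, with the weak$^*$ topology. We are ready for the main result.

\begin{theorem}\label{thm:main}
Let $\Delta$ be a metrizable Choquet simplex and $\omega\in\Delta$. Then there exists a second countable unimodular totally disconnected locally compact group $G$ such that $C^*_r(G)$ is simple and there is an isomorphism of topological cones $T(G)\cong\R_+\Delta$ mapping the Plancherel trace to $\omega$.
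\end{theorem}

We will deduce it from a statement about Markov chains. Let $(S_n)_{n\ge0}$ be nonempty finite sets and $P=(P_n)_{n\ge0}$ be a sequence of stochastic $S_n\times S_{n+1}$ matrices. Denote by $\Har(P)$ the cone of sequences $h=(h_n)_{n\ge0}$ of vectors $h_n\in\R_+^{S_n}$ such that
$$
h_n=P_nh_{n+1}\qquad\text{for all}\quad n\ge0,
$$
with the topology of pointwise convergence. It contains the constant function $1$.

\begin{lemma}\label{lem:perturb}
Assume $P$ and $Q$ are two such sequences, and $e^{-\eps_n}P_n\le Q_n\le e^{\eps_n}P_n$ for numbers $\eps_n>0$ with $\sum_n\eps_n<\infty$. Then there is an isomorphism of topological cones $\Har(P)\cong\Har(Q)$ mapping $1$ to $1$.
\end{lemma}

\bp
For $h\in\Har(P)$ and $m\ge n$, put $h^{(m)}_n=Q_n\cdots Q_{m-1}h_m$, so that $h^{(n)}_n=h_n$. From $e^{-\eps_m}h_m\le Q_mh_{m+1}\le e^{\eps_m}h_m$ we get
$$
e^{-\eps_m}h^{(m)}_n\le h^{(m+1)}_n\le e^{\eps_m}h^{(m)}_n.
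$$
Hence the limit $\Phi(h)_n=\lim_mh^{(m)}_n$ exists, and with $\delta_m=\sum_{k\ge m}\eps_k$ we have
\begin{equation}\label{eq:perturb}
e^{-\delta_m}h^{(m)}_n\le\Phi(h)_n\le e^{\delta_m}h^{(m)}_n\qquad\text{for all}\quad m\ge n.
\end{equation}
The map $\Phi\colon\Har(P)\to\Har(Q)$ is additive and positively homogeneous, it fixes $1$, and it is continuous by~\eqref{eq:perturb}. Exchanging the roles of $P$ and $Q$ we get a map $\Psi\colon\Har(Q)\to\Har(P)$. By~\eqref{eq:perturb} we have $e^{-\delta_m}h_m\le\Phi(h)_m\le e^{\delta_m}h_m$. Applying $P_n\cdots P_{m-1}$ and letting $m\to\infty$, we see that $\Psi(\Phi(h))=h$. By symmetry, $\Psi$ is the inverse of $\Phi$.
\ep

\begin{proposition}\label{prop:chain}
Assume $S_0$ consists of one point and the stochastic matrices $P_n$ have strictly positive entries. Then there exists a second countable unimodular totally disconnected locally compact group $G$ such that $C^*_r(G)$ is simple and there is an isomorphism of topological cones $T(G)\cong\Har(P)$ mapping $\tau$ to $1$.
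\end{proposition}

\bp
Let $G_0$ be the trivial group, with the partition consisting of the projection $1$. Apply Proposition~\ref{prop:matrix} repeatedly, using $P_n$ and $\eps_n=2^{-n}$ at the $n$th step. We get successive enlargements~$G_n$, partitions $(z_{n,s})_{s\in S_n}$ of $A_n=C^*_r(G_n)$ and stochastic matrices $Q_n$. Let $G$ be the group given by Lemma~\ref{lem:limit}.

Let $J$ be a nonzero ideal of $C^*_r(G)$. If $J\cap A_n=0$ for all $n$, then the quotient map is isometric on the dense subalgebra $\bigcup_nA_n$, which is impossible. So $J\cap A_n\ne0$ for all large $n$. For such $n$, Proposition~\ref{prop:matrix}(2) applied to $J\cap A_{n+1}$ gives $A_n\subset J$. Therefore $J=C^*_r(G)$.

Put $\tau_{n,s}=\tau(z_{n,s}\,\cdot)\in T(G_n)$. By Proposition~\ref{prop:matrix}(1),
\begin{equation}\label{eq:restrict}
\tau_{n+1,j}|_{A_n^\infty}=\sum_{s\in S_n}Q_n(s,j)\tau_{n,s}.
\end{equation}
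As the entries of $Q_n$ are strictly positive, it follows by induction that all the traces $\tau_{n,s}$ are nonzero. For a fixed $n$ they are supported on mutually orthogonal ideals, so they are linearly independent.

If $\psi\in T(G)$, then Proposition~\ref{prop:matrix}(3), applied to the restriction of $\psi$ to $A_{n+1}^\infty$, shows that
$$
\psi|_{A_n^\infty}=\sum_{s\in S_n}h_n(s)\tau_{n,s}
$$
for a unique $h_n\in\R_+^{S_n}$. By~\eqref{eq:restrict}, a sequence of traces of this form is compatible with the restriction maps if and only if $h_n=Q_nh_{n+1}$ for all $n$. Lemma~\ref{lem:limit}(2) now gives an isomorphism $T(G)\cong\Har(Q)$, under which $\tau$ corresponds to $1$. It remains to use Lemma~\ref{lem:perturb}.
\ep

\bp[Proof of Theorem~\ref{thm:main}]
By~\cite{Bla,Goo}, there is a separable simple unital AF-algebra $D$ whose space of tracial states is affinely homeomorphic to $\Delta$. The cone of bounded positive traces on $D$ is then $\R_+\Delta$. Write $D$ as the closure of an increasing union of unital finite dimensional subalgebras $D_n$, with $D_0$ the scalars. Let $S_n$ be the set of simple summands of $D_n$ and $M_n$ be the $S_n\times S_{n+1}$ matrix of multiplicities of the inclusion $D_n\subset D_{n+1}$. Since $D$ is simple, after passing to a subsequence we may assume that all entries of the matrices $M_n$ are strictly positive.

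By evaluating at minimal projections we identify the bounded positive traces on $D$ with the sequences of vectors $x_n\in\R_+^{S_n}$ such that $x_n=M_nx_{n+1}$. Let $(\omega_n)_n$ be the sequence defined by $\omega$. Its entries are strictly positive, as a nonzero trace on a simple C$^*$-algebra is faithful. The matrices
$$
P_n(s,j)=\frac{M_n(s,j)\,\omega_{n+1}(j)}{\omega_n(s)}
$$
are stochastic and have strictly positive entries, and the formula $h_n(s)=x_n(s)/\omega_n(s)$ defines an isomorphism $\R_+\Delta\cong\Har(P)$ mapping $\omega$ to $1$. So the theorem follows from Proposition~\ref{prop:chain}.
\ep

The center of the group von Neumann algebra can be read off from the position of the Plancherel trace in $T(G)$.

\begin{corollary}\label{cor:center}
For $G$ as in Theorem~\ref{thm:main}, the algebra $L(G)$ is a factor if and only if $\omega$ is an extreme point of $\Delta$. Every nonzero abelian von Neumann algebra with separable predual is isomorphic to the center of $L(G)$ for some second countable unimodular C$^*$-simple group $G$.
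\end{corollary}

\bp
Put $A=C^*_r(G)$ and $M=L(G)$, and let $Z$ be the center of $M$. For every compact open subgroup $K$, the vector $\xi_K$ defines an extension of $\tau$ to a faithful normal finite trace on $p_KMp_K$, which is the weak closure of $p_KAp_K$. Since $A$ is simple, $p_K$ has central support $1$ in $M$, so $c\mapsto cp_K$ is an isomorphism of $Z$ onto the center of $p_KMp_K$.

Assume $\psi\in T(G)$ is dominated by a multiple of $\tau$. By the Radon--Nikodym theorem for finite traces there is a unique $c\in Z_+$ such that $\psi=\tau(c\,\cdot)$ on $p_KAp_K$. By uniqueness, $c$ does not depend on $K$. Thus $c\mapsto\tau(c\,\cdot)$ is an affine bijection of $Z_+$ onto the cone of traces dominated by multiples of~$\tau$. In particular, $Z$ is trivial if and only if $\tau$ spans an extremal ray of $T(G)$. This proves the first claim.

An algebra as in the second claim has the form $L^\infty(Y,\nu)$ for a compact metrizable space $Y$ and a Borel probability measure $\nu$. Let $\Delta$ be the simplex of probability measures on $Y$ and $\omega=\nu$. The measures dominated by multiples of $\nu$ are those with densities in $L^\infty(Y,\nu)_+$. Hence we get a unital linear order isomorphism $Z\cong L^\infty(Y,\nu)$. It induces a bijection between the pure states, that is, between the characters, so it is a $*$-isomorphism.
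\ep

The simplest nonfactorial case does not require the theorem of Blackadar and Goodearl.

\begin{example}
Take $S_n=\{0,1\}$ for $n\ge1$, $P_0=(\frac12,\frac12)$ and
$$
P_n=\begin{pmatrix}1-4^{-n}&4^{-n}\\4^{-n}&1-4^{-n}\end{pmatrix}\qquad(n\ge1).
$$
The numbers $\gamma_n=\prod_{k\ge n}(1-2\cdot4^{-k})$ are strictly positive and increase to $1$. The elements of $\Har(P)$ are given by $h_0=\alpha$ and
$$
h_n=(\alpha+\beta\gamma_n,\ \alpha-\beta\gamma_n)\quad(n\ge1),\qquad\text{where}\quad|\beta|\le\alpha.
$$
This cone has two extremal rays, and $1$ lies on neither of them. Proposition~\ref{prop:chain} and the proof of Corollary~\ref{cor:center} therefore give a C$^*$-simple group $G$ such that $L(G)$ is a direct sum of two factors.\er
\end{example}

\begin{remark}
If $\Delta$ is not a point, then by Lemma~\ref{lem:full} each of the simple unital C$^*$-algebras $p_KC^*_r(G)p_K$ has more than one tracial state. Hence it contains an element whose averages under unitary conjugation stay away from the scalars. So the characterization of C$^*$-simplicity by Powers averaging in~\cite{Haa,Ken} does not carry over to these corners.

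Unimodularity is not the source of the phenomenon. By~\cite{Suz2}, there is a nonunimodular C$^*$-simple group $H$ such that $L(H)$ is a factor of type III. A minimal tensor product of simple C$^*$-algebras is simple, so $G\times H$ is C$^*$-simple, while $L(G\times H)$ is of type III and has the same center as $L(G)$.\er
\end{remark}

\begin{remark}\label{rem:discrete}
The groups $G_n$ in the construction cannot all be taken discrete. To see this, assume that $G$ is an increasing union of open subgroups $L_n$ with compact open normal subgroups $K_n\subset L_n$ decreasing to $\{e\}$, as in~\cite{Suz1}, and that $\psi\in T(G)$ is not a multiple of $\tau$. Then $\psi(\lambda_gp_{K_n})\ne0$ for some $n$ and $g\in L_n\setminus K_n$. By~\cite{BKKO}, every trace on the reduced C$^*$-algebra of a discrete group vanishes at the group elements outside the amenable radical. Applying this to $L_m/K_m$, we see that $gK_n$ intersects the amenable radical $R_m$ of $L_m$ for all $m\ge n$. Since $R_{m+1}\cap L_m\subset R_m$, by compactness there is $h\in gK_n$ that lies in all these radicals. The closed normal subgroup of $G$ generated by $h$ is then amenable and nontrivial, so $G$ is not C$^*$-simple.\er
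\end{remark}

\bigskip

\begin{thebibliography}{BKKO17}

\bibitem[Bla80]{Bla} B.~Blackadar, \emph{Traces on simple AF C$^*$-algebras}, J. Funct. Anal. \textbf{38} (1980), 156--168.

\bibitem[BKKO17]{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy, and N.~Ozawa, \emph{C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem[BM00]{BM} M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 113--150.

\bibitem[Goo77]{Goo} K.~R. Goodearl, \emph{Algebraic representations of Choquet simplexes}, J. Pure Appl. Algebra \textbf{11} (1977), 111--130.

\bibitem[Haa15]{Haa} U.~Haagerup, \emph{A new look at C$^*$-simplicity and the unique trace property of a group} (2015), available at arXiv:1509.05880.

\bibitem[Har07]{dlH} P.~de la Harpe, \emph{On simplicity of reduced C$^*$-algebras of groups}, Bull. Lond. Math. Soc. \textbf{39} (2007), 1--26.

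\bibitem[Hum26]{Hum} J.~B. Hume, \emph{Quasi-regular representations, algebraic covers, and singular ideals}, preprint (2026), available at arXiv:2612.01690.

\bibitem[KK17]{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced C$^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem[Ken20]{Ken} M.~Kennedy, \emph{An intrinsic characterization of C$^*$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020), 1105--1119.

\bibitem[KR17]{KR} M.~Kennedy and S.~Raum, \emph{Traces on reduced group C$^*$-algebras}, Bull. Lond. Math. Soc. \textbf{49} (2017), 988--990.

\bibitem[Muk22]{Muk} M.~Mukohara, \emph{C$^*$-simplicity of relative profinite completions of generalized Baumslag--Solitar groups}, preprint (2022).

\bibitem[NS23]{NS} S.~Neshveyev and G.~Schwartz, \emph{Non-Hausdorff \'etale groupoids and C$^*$-algebras of left cancellative monoids}, M\"unster J. Math. \textbf{16} (2023), 147--175.

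\bibitem[Ols77]{Ols} G.~I. Ol'shanskii, \emph{Classification of irreducible representations of groups of automorphisms of Bruhat--Tits trees}, Funct. Anal. Appl. \textbf{11} (1977), 26--34.

\bibitem[Pow75]{Pow} R.~T. Powers, \emph{Simplicity of the C$^*$-algebra associated with the free group on two generators}, Duke Math. J. \textbf{42} (1975), 151--156.

\bibitem[Rau19]{Rau} S.~Raum, \emph{C$^*$-simplicity of locally compact Powers groups}, J. Reine Angew. Math. \textbf{748} (2019), 173--205; erratum, ibid. \textbf{772} (2021), 223--225.

\bibitem[Smi17]{Smi} S.~M. Smith, \emph{A product for permutation groups and topological groups}, Duke Math. J. \textbf{166} (2017), 2965--2999.

\bibitem[Suz17]{Suz1} Y.~Suzuki, \emph{Elementary constructions of non-discrete C$^*$-simple groups}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1369--1371.

\bibitem[Suz22]{Suz2} Y.~Suzuki, \emph{C$^*$-simplicity has no local obstruction}, Forum Math. Sigma \textbf{10} (2022), available at arXiv:2103.10404.

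\end{thebibliography}

\end{document}
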